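\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{qn}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{rmk}[theorem]{Remark}

\newcommand{\Hyp}{\mathbb H}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathcal P}
\newcommand{\TT}{\mathcal T}
\newcommand{\CC}{\mathcal C}
\newcommand{\UU}{\mathcal U}
\newcommand{\Isom}{\operatorname{Isom}}

\begin{document}

\title[Cannon-Thurston Maps in Codimension One]{Failure of Cannon-Thurston Maps for Closed 3-Manifold Groups in Hyperbolic 4-Space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct a discrete faithful action of a closed hyperbolic 3-manifold group on $\Hyp^4$ whose limit set is connected but not locally connected. It admits no Cannon-Thurston map. Thus the existence theorem for surface groups in $\Hyp^3$ has no analogue one dimension up, even in codimension one. The main step is an embedding theorem. Every non-abelian, finitely generated free Kleinian group in $S^3$ that preserves a component of its domain of discontinuity is a retract of a closed hyperbolic 3-manifold group, which acts discretely and faithfully on $\Hyp^4$ with no new parabolics. We also obtain geometrically infinite actions of closed 3-manifold groups on $\Hyp^4$ without parabolics.
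\end{abstract}

\subjclass[2020]{30F40, 57K32 (Primary); 20F55, 20F67, 22E40 (Secondary)}

\maketitle
\tableofcontents

\section{Introduction}

Let a closed hyperbolic surface group act discretely and faithfully on $\Hyp^3$. Its limit set can be a quasicircle, a dendrite or the whole sphere. Question 14 of Thurston \cite{Th} asks whether it is always an equivariant continuous image of the circle. Cannon and Thurston \cite{CT} proved this for fibers of closed hyperbolic 3-manifolds. Mj proved it for degenerate surface groups and showed that connected limit sets of finitely generated Kleinian groups in $S^2$ are locally connected \cite{Mj14}. He treated handlebody groups and other groups with compressible boundary in \cite{Mj17}.

Separation plays a large part in that theory: a surface separates a 3-manifold, and a circle separates the 2-sphere. The setting one dimension up that retains this feature is the following.

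\begin{qn}\label{question}
Let $N$ be a closed hyperbolic 3-manifold and $\rho:\pi_1(N)\to\Isom(\Hyp^4)$ a discrete faithful representation. Is there a continuous equivariant map from $S^2=\partial\pi_1(N)$ onto the limit set of $\rho$? Is the limit set at least locally connected?
\end{qn}

A map as in Question \ref{question} is a {\bf Cannon-Thurston map}. Baker and Riley \cite{BR} found a free subgroup of a hyperbolic group with no such map; see also \cite{MO}. The work closest to ours is recent. Dular \cite{Du} constructs a surface group action on a real hyperbolic space with no Cannon-Thurston map, and \cite{Free} gives a free subgroup without one in a real hyperbolic convex cocompact group. These groups have cohomological dimension two and one, and they act in codimension at least two. We answer both parts of Question \ref{question} in the negative.

\medskip

\noindent{\bf Theorem \ref{main}.} {\it There exist a closed hyperbolic 3-manifold $N$ and a discrete faithful representation $\rho:\pi_1(N)\to\Isom^+(\Hyp^4)$ whose limit set is connected but not locally connected. In particular, there is no continuous $\rho$-equivariant map $S^2\to S^3$.}

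\medskip

By \cite{Mj14}, dimension four is the lowest in which a connected limit set of a finitely generated group can fail to be locally connected.

A closed 3-manifold group has many relations, which makes its representations hard to prescribe. The next theorem shows that they nevertheless contain a large part of the theory of free groups. We write $\Lambda(H)$ for the limit set of $H$ and $\Omega(H)$ for its complement in $S^3$.

\medskip

\noindent{\bf Theorem \ref{embed}.} {\it Let $H<\Isom^+(\Hyp^4)$ be a discrete free group of finite rank at least two. Let $\Omega_*\subset\Omega(H)$ be a non-empty, connected, $H$-invariant open set. Then there exist a closed hyperbolic 3-manifold $N$, an embedding of $H$ in $\pi_1(N)$ as a retract, and a discrete faithful representation $\rho:\pi_1(N)\to\Isom^+(\Hyp^4)$ extending the inclusion of $H$, with the following properties.
\begin{enumerate}
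\item There is a compact set $Q\subset\Omega_*$ such that the limit set of $\rho$ lies in $\Lambda(H)\cup H\cdot Q$.
\item Every parabolic element of $\rho(\pi_1(N))$ is conjugate in $\Isom(\Hyp^4)$ to an element of $H$.
\end{enumerate}}

\medskip

Applying this to the degenerate handlebody groups studied in \cite{Mj17} gives geometrically infinite representations of closed 3-manifold groups without parabolics (Corollary \ref{degenerate}).

Several of the tools are borrowed. Fiber subgroups of 3-manifold groups were used to build pathological Kleinian groups in $S^3$ by Kapovich and Potyagailo \cite{KP}, and were combined with accidental parabolics by Kapovich \cite{Ka}. Reflection groups in round balls arranged along a surface appear in work of Apanasov and Tetenov \cite{AT}; compare Gromov, Lawson and Thurston \cite{GLT}. Closing up a manifold with boundary by reflections is Davis' trick \cite{Da}, and the deformations we use are the bendings of Johnson and Millson \cite{JM}. To these we add two ingredients:
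\begin{enumerate}
\item[a)] a free group whose limit set lies in a thin tube about a line, and which can be combined with a dilation although the two share a limit point;
\item[b)] a chain of right-angled dodecahedra whose bending parameters control all ten degrees of freedom of its far end, so that it can be closed up exactly along any given loop.
\end{enumerate}

\begin{rmk}\label{limits}
Theorem \ref{main} falls short of the strongest possible statement. The representation has accidental parabolics, coming from the punctures of a fiber. The three-dimensional local connectivity theorem allows parabolics, so the contrast is a real one. But we do not settle Question \ref{question} for representations without parabolics; Corollary \ref{reduction} only reduces the search for such a counterexample to free groups. Nor do we obtain a closed 3-manifold group with limit set $S^3$.
\end{rmk}

\subsection{Outline of Paper and Scheme of Proof}
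Section \ref{prel} collects standard facts. In Section \ref{free} we bend the reflection group $G$ of a finite volume polyhedron into $\Hyp^4$ until a rank one cusp appears. With that cusp at infinity, $\Lambda(G)$ lies in a tube about a line. A virtual fiber $F$ of $G$ has the same limit set, and we choose it so that none of its non-trivial elements fixes infinity. Then $F$ and a dilation $s$ generate a discrete free group $H$. The tubes containing the sets $s^{-n}\Lambda(F)$ accumulate on a line.

Section \ref{closing} proves Theorem \ref{embed} and is independent of Section \ref{free}. We surround an $H$-invariant tree in $\Omega_*$ by small round balls that meet at right angles, in the pattern of the faces of a polyhedron in $\Hyp^3$. The group generated by $H$ and the reflections in these balls is then isomorphic to a cocompact lattice in $\Isom(\Hyp^3)$.

Section \ref{failure} checks that the new balls do not join up the accumulating tubes. Section \ref{applications} contains further applications.

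\section{Preliminaries}\label{prel}

We identify $\Isom(\Hyp^4)$ with the M\"obius group of $S^3=\R^3\cup\{\infty\}$.

\subsection{Cannon-Thurston Maps}

\begin{lemma}\label{basic}
Let $N$ be a closed hyperbolic 3-manifold, and let $\rho:\pi_1(N)\to\Isom(\Hyp^4)$ be discrete and faithful with limit set $\Lambda$. Then $\Lambda$ is connected. If there is a continuous equivariant map $S^2\to S^3$, then $\Lambda$ is locally connected.
\end{lemma}

\begin{proof}
Choose a continuous equivariant map $f:\Hyp^3\to\Hyp^4$. It is proper. The closures in $\Hyp^4\cup S^3$ of the images of the complements of larger and larger balls are nested continua, and their intersection is $\Lambda$. So $\Lambda$ is connected.

The action on $S^2$ is minimal. Hence the image of a continuous equivariant map $S^2\to S^3$ is a minimal closed invariant set, and so equals $\Lambda$. A metrizable continuous image of $S^2$ is locally connected.
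\end{proof}

\subsection{Right-Angled Reflection Groups}
For a closed round ball $B\subset S^3$, let $\widehat B\subset\Hyp^4$ be the closed half-space it spans. Two balls are {\bf orthogonal} if their boundary spheres meet at right angles. We use the following form of Poincar\'e's theorem; see \cite{Vi}.

\begin{theorem}\label{poincare}
Let $\{B_i\}$ be closed round balls in $S^3$ such that any two are orthogonal or have disjoint interiors. Assume that for each $\epsilon>0$ only finitely many have spherical diameter more than $\epsilon$, and that their union is not dense. Let $r_i$ be the reflection in $\partial B_i$, let $W=\langle r_i\rangle$, and let $\PP$ be the closure of $\Hyp^4\setminus\bigcup\widehat B_i$. Then:
\begin{enumerate}
\item $W$ is discrete, with defining relations $r_i^2=1$, and $r_ir_j=r_jr_i$ for $B_i,B_j$ orthogonal.
\item $\PP$ meets each $W$-orbit exactly once. The stabilizer of $x\in\PP$ is generated by those $r_i$ that fix $x$.
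\item If $w\neq1$, then $w\PP\subset\widehat B_i$ for some $i$.
\end{enumerate}
\end{theorem}

The same conclusions hold for a locally finite right-angled polyhedron in $\Hyp^3$.

\subsection{Virtual Fibrations}
We shall need two results of Agol on the RFRS condition, which passes to subgroups.

\begin{theorem}\cite[Theorems 2.2 and 5.1]{Ag}\label{agol}
A finitely generated right-angled Coxeter group has a RFRS subgroup of finite index. Let $M$ be a compact, orientable, irreducible 3-manifold with $\chi(M)=0$ and $\pi_1(M)$ RFRS, and let $0\ne f\in H^1(M)$. Then the pullback of $f$ to some finite cover lies in the closure of the cone over a fibered face.
\end{theorem}

\section{A Free Group with Accumulating Tubes}\label{free}

\subsection{Creating a Rank One Cusp}
Contract one edge of a dodecahedron to a four-valent vertex. The dual graph is the icosahedron with one edge removed, and it has one quadrilateral face. Every 3-cycle bounds a face. Every 4-cycle other than the quadrilateral has a chord. Opposite corners of the quadrilateral have no common neighbor off it. By Andreev's theorem \cite{An1}, this combinatorial type is realized by a right-angled polyhedron $D\subset\Hyp^3$ of finite volume with one ideal vertex.

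Number the faces $f_0,\dots,f_{11}$ so that $f_0$ is compact, and let $\Pi_i$ be the plane of $f_i$. If $f_i$ is not adjacent to $f_0$, then $\Pi_i$ is at positive distance from $\Pi_0$ \cite{An2}. Let $t>0$ be the least of these distances, and suppose that $\Pi_1$ attains it.

Regard $\Hyp^3$ as a round open ball $U\subset S^3$. Let $B_i\subset S^3$ be the closed ball, orthogonal to $\partial U$, for which $B_i\cap U$ is the half-space bounded by $\Pi_i$ that does not contain $D$. Now {\it replace} $B_0$ by the ball whose intersection with $U$ is the closed $t$-neighborhood of this half-space. We keep the name $B_0$.

Balls correspond to unit spacelike vectors in $\R^{4,1}$. If $n$ is the vector of $U$, the replacement changes the vector $v_0$ of $B_0$ to $(v_0+\sinh t\cdot n)/\cosh t$. Its products with the other $v_i$ are divided by $\cosh t$. So orthogonal pairs remain orthogonal, and the other pairs still have disjoint interiors. The balls $B_0$ and $B_1$ are now tangent at a point $\zeta\in U$.

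Let $C^+$ be the set of points of $U$ lying in none of the twelve balls.

\begin{lemma}\label{chamber}
The set $C^+$ is non-empty and connected. Each sphere $\partial B_i$ contains a point of $U$ that lies in no other ball.
\end{lemma}

\begin{proof}
Use coordinates $(b,h)$ on $\Hyp^3$, where $b$ is the nearest point of $\Pi_0$ and $h$ is the signed distance to $\Pi_0$. The faces adjacent to $f_0$ are perpendicular to it. Hence $D=\{(b,h):b\in f_0,\ 0\le h\le u(b)\}$, where $u(b)\in[t,\infty]$ is the first height at which one meets the plane of a non-adjacent face. Each such plane has at most one point at distance $t$ from $\Pi_0$, so $u(b)=t$ for only finitely many $b$. Therefore
\[
C^+=\{(b,h):b\in\operatorname{int}f_0,\ t<h<u(b)\}
\]
is non-empty and connected. For $i\ge1$, take an interior point of $f_i$ at height more than $t$. For $i=0$, take $(b,t)$ with $b\in\operatorname{int}f_0$ and $u(b)>t$.
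\end{proof}

By Theorem \ref{poincare}, the group $G=\langle r_0,\dots,r_{11}\rangle$ is discrete, and it is isomorphic to the reflection group of $D$. Let $\PP$ be its fundamental polyhedron in $\Hyp^4$.

Choose coordinates with $\zeta=\infty$, $B_0=\{x_1\le0\}$ and $B_1=\{x_1\ge1\}$. Then $T=r_1r_0$ is a translation in the $x_1$-direction. Any other ball containing $\infty$ overlaps $B_0$ or $B_1$, and it follows that it is a half-space orthogonal to both. No two such half-spaces are parallel. Indeed, the balls $B_i$ with $i\geq 1$ are symmetric in $\partial U$, so two of them can be tangent only on $\partial U$, whereas $\zeta\in U$.

There are thus at most two such half-spaces, and their boundary planes contain a common line $\ell$ in the $x_1$-direction. Let $G_\infty$ be generated by the reflections in all the balls that contain $\infty$. It preserves $\ell$ and contains $\langle T\rangle$ with finite index.

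The remaining balls are bounded. Choose $R$ so large that they lie within distance less than $R$ of $\ell$, and put
\[
E=\{x\in\R^3:d(x,\ell)>R\}.
\]

\begin{lemma}\label{precise}
\begin{enumerate}
\item If $g\in G\setminus G_\infty$, then $gE\cap E=\emptyset$. Also $E\subset\Omega(G)$.
\item There is a connected $G$-invariant open set $\Omega_1\subset\Omega(G)$, containing $C^+$, each point of which has a neighborhood meeting at most two of the sets $gE$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\widehat E$ be the set of points in the upper half-space model of $\Hyp^4$ at Euclidean distance more than $R$ from $\ell$. It is $G_\infty$-invariant and misses the half-spaces spanned by the bounded balls. So $\widehat E\subset G_\infty\PP$. If $x,gx\in\widehat E\cap\PP$, then Theorem \ref{poincare}(2) gives $g\in G_\infty$. Hence $g\widehat E\cap\widehat E=\emptyset$ for $g\notin G_\infty$, and the same follows for $E$. Since $G_\infty$ acts properly on $\R^3$, this proves (1).

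For each $i$, take a point of $\partial B_i$ as in Lemma \ref{chamber}. Surround it by a small open $r_i$-invariant ball $V_i\subset U$ that misses the other $B_j$. Let $\Omega_1$ be the union of the $G$-translates of $C^+\cup\bigcup V_i$. It is connected, because $V_i$ meets both $C^+$ and $r_iC^+$.

The half-space spanned by $V_i$ lies in $\PP\cup r_i\PP$, and a small half-space at a point of $C^+$ lies in $\PP$. So $\Omega_1\subset\Omega(G)$. Moreover, $gE$ can meet $V_i$ only if $gG_\infty$ contains $1$ or $r_i$, and it can meet $C^+$ only if $g\in G_\infty$. This proves (2).
\end{proof}

\subsection{The Fiber}

\begin{lemma}\label{fiber}
There is a free group $F<G\cap\Isom^+(\Hyp^4)$ of finite rank with $\Lambda(F)=\Lambda(G)$ and $F\cap G_\infty=\{1\}$.
\end{lemma}

\begin{proof}
Killing $r_2,\dots,r_{11}$ retracts $G$ onto the infinite dihedral group $\langle r_0,r_1\rangle$. So a subgroup of finite index in $G$ has a homomorphism to $\Z$ that is non-zero on a power of $T$. Pass to a further subgroup of finite index which is torsion-free, is RFRS, and consists of words of even length. It is the fundamental group of an orientable cusped hyperbolic 3-manifold of finite volume.

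Being non-zero on a power of $T$ is an open condition on a cohomology class. So Theorem \ref{agol} gives a subgroup $G'$ of finite index and a fibered class $\varphi:G'\to\Z$ that is non-zero on a power of $T$. Let $F=\ker\varphi$. The fiber has punctures, so $F$ is free of finite rank. It is an infinite normal subgroup of $G'$, so $\Lambda(F)=\Lambda(G)$. Every non-trivial element of $G'\cap G_\infty$ has a power that is a non-trivial power of $T$. Hence $F\cap G_\infty=\{1\}$.
\end{proof}

\subsection{Adding a Dilation}
After a similarity, we may write $\R^3=\R\times\C$ and
\[
\R^3\setminus E=\TT:=\R\times\Delta,\qquad \Delta=\{z:|z-3|\le1\}.
\]
Let $s(x)=3x$. The discs $3^n\Delta$, $n\in\Z$, are pairwise disjoint. Put
\[
K=\R\times\Big(\{0\}\cup\bigcup_{n\ne0}3^n\Delta\Big),\qquad Y=E\setminus K,\qquad p=(1,0).
\]
The set $K$ is closed in $\R^3$ and lies in $E$. The set $Y$ is open, connected and $s$-invariant. Let $H=\langle F,s\rangle$.

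\begin{prop}\label{H}
The group $H$ is discrete and equals $F*\langle s\rangle$. Further:
\begin{enumerate}
\item $Y\subset\Omega(H)$.
\item The point $p$ is a limit of points of $\Lambda(H)\setminus(\R\times\{0\})$.
\item There is a connected $H$-invariant open set $\Omega_*\subset\Omega(H)$ with the following property: for every compact $Q\subset\Omega_*$, some neighborhood of $p$ misses $Y\cap H\cdot Q$.
\end{enumerate}
\end{prop}

\begin{proof}
By Lemmas \ref{precise} and \ref{fiber}, $fE\subset\TT$ for every $f\in F\setminus\{1\}$. Also $s^n\TT\subset K\subset E$ for $n\ne0$. Every element of $F*\langle s\rangle$ has the form
\[
h=f_0s^{n_1}f_1\cdots s^{n_k}f_ks^m,
\]
where $k\geq 0$, $f_j\in F$, and $n_j\ne0$ and $f_j\ne1$ for $j\ge1$. We obtain
\begin{equation}\label{pingpong}
hY=f_0Y\ \text{ if } k=0,\qquad hY\subset f_0K\ \text{ if } k\ge1.
\end{equation}
So $hY\cap Y=\emptyset$ unless $h\in\langle s\rangle$. As $\langle s\rangle$ acts properly on $Y$, the group $H$ is the free product, it is discrete, and (1) holds.

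For (2), take $x\in\Lambda(F)\cap\R^3$. It lies in $\TT$. The set $\Lambda(F)=\Lambda(G)$ is invariant under $T$, which is a translation along the factor $\R$. So there are integers $m_n$ with $s^{-n}T^{m_n}x\to p$. These points lie in $\Lambda(H)\cap s^{-n}\TT$, as required.

For (3), put $\Omega_2=(\Omega_1\setminus F\cdot K)\cup F\cdot Y$. The sets $fE$, $f\in F$, are disjoint and locally finite in $\Omega_1$, and $f\infty\notin\Omega_1$. So $\Omega_2$ is open. By \eqref{pingpong}, each point of $\Omega_2$ has a neighborhood meeting at most two of the sets $hY$.

We check that $\Omega_2\subset\Omega(H)$. Fix $y\in Y$, and let $V$ be an open set with compact closure in $\Omega_1\setminus F\cdot K$. The points of $Hy$ in $V$ have the form $fs^my$, with $f$ in a finite set. For fixed $f$, these points accumulate only at $f(0)\in fK$ and at $f\infty$. So $V$ contains finitely many points of $Hy$, and therefore misses $\Lambda(H)$.

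Let $\Omega_*$ be the component of $H\cdot\Omega_2$ that contains $Y$. It is $s$-invariant. We show that it is $F$-invariant. The points of $\R^3$ near $\infty$ that lie in no $B_i$ belong to $U$, and hence to $C^+$. Some of them satisfy $|z|=5\cdot3^n$ for a large $n$, so we may take $y\in Y\cap C^+$.

Given $f\in F$, join $y$ to $fy$ by a path in $\Omega_1$. It meets finitely many of the sets $f'K$, $f'\in F$. Just before its first visit to $f'K$, and just after its last, the path lies in $f'E\setminus f'K=f'Y$. Replace the part in between by a path in the connected set $f'Y$. After finitely many such replacements the path lies in $\Omega_2$. So $f\Omega_*=\Omega_*$.

Finally, let $Q\subset\Omega_*$ be compact. It meets only finitely many translates of $Y$, say $h_1Y,\dots,h_kY$. Hence
\[
Y\cap H\cdot Q\subset\bigcup_{j=1}^k\bigcup_{n\in\Z}s^nh_j^{-1}Q .
\]
Each $h_j^{-1}Q$ is a compact subset of $\Omega(H)$, so it omits $0$ and $\infty$. Its $s$-translates therefore accumulate only at $0$ and $\infty$. None of them contains $p$, since $p\in\Lambda(H)$ by (2). This proves (3).
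\end{proof}

\section{From Free Groups to Closed 3-Manifold Groups}\label{closing}

\subsection{Trees of Blocks}
Place twelve balls of radius $1$ at the vertices of a regular icosahedron in $\R^3$ with edge length $\sqrt2$ and center $0$. The balls at adjacent vertices are orthogonal. The other pairs are disjoint, as their centers are at distance at least $\sqrt2(1+\sqrt5)/2>2$. All twelve balls are orthogonal to one sphere $\Sigma$ centered at $0$. They cut out a regular right-angled dodecahedron in the hyperbolic space bounded by $\Sigma$.

A {\bf block} is a M\"obius image of this configuration. The five neighbors of a ball in a block form a {\bf ring}.

\begin{defn}
A {\bf tree of blocks} is a tree with a block at each vertex, together with the following data. For each edge at a vertex, a ball of that vertex's block is chosen, called a {\bf port}. The ports of a block are pairwise disjoint. The rings around the ports at the two ends of an edge consist of the same five balls.

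Discard the ports, and identify the two copies of each ball in a shared ring. The resulting objects are the {\bf beads}. Two beads are {\bf adjacent} if they are orthogonal members of one block. The tree is {\bf admissible} if distinct non-adjacent beads are disjoint.
\end{defn}

Given a tree of blocks, take a regular right-angled dodecahedron for each block. Glue them along the faces corresponding to ports, matching the edges that correspond to the same bead. The glued faces of each dodecahedron are disjoint, so all dihedral angles of the result are $\pi/2$ or $\pi$. The result is simply connected and locally convex, and hence is a convex right-angled polyhedron $P\subset\Hyp^3$. Its faces correspond to the beads, and two faces meet exactly when the beads are adjacent.

\subsection{Coaxial Chains}
Fix a line in $\R^3$, and let $(x,y,\theta)$ be cylindrical coordinates about it, with $y>0$ the distance to the line. Give the half-plane of points $z=(x,y)$ its hyperbolic metric. The group $PSL_2(\R)$ acts on $S^3$ by M\"obius maps preserving $\theta$. Put
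\[
q(z,z')=\frac{|z-z'|^2}{yy'}=2\cosh d(z,z')-2 .
\]

Suppose that the line passes through two opposite vertices of the icosahedron. The other ten balls form two rings, rotated by $\pi/5$ relative to each other. The centers of each ring lie at distance $a$ from the line, where $a^2=1+1/\sqrt5$. The planes of the two rings are also at distance $a$.

The balls of one ring are orthogonal to a circle about the line, of radius $\sqrt{a^2-1}=5^{-1/4}$. This circle is a point $z$ of the half-plane, the {\bf position} of the ring. Each ball of the ring projects onto a closed hyperbolic disc centered at $z$, and is preserved by the stabilizer of $z$ in $PSL_2(\R)$. We call an element of this stabilizer a {\bf hinge rotation}.

The positions of the two rings satisfy $q=\alpha$, where
\[
\alpha=a^2\sqrt5=1+\sqrt5 .
\]
Two of the discs, at the same height $5^{-1/4}$, are disjoint exactly when their $x$-coordinates differ by more than $2$. By homogeneity, the discs at any two positions are disjoint exactly when $q>\beta$, where
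\[
\beta=4\sqrt5<4\alpha .
\]

Thus a sequence $z_i$ with $q(z_i,z_{i+1})=\alpha$ defines a chain of blocks, with a ring at each $z_i$ and with the angular positions of the rings alternating. The chain is admissible if $q(z_i,z_j)>\beta$ whenever $|i-j|\ge2$.

Suppose that $x_i$ is non-decreasing and that $y_{i+1}/y_i=\lambda_i\leq 1$. The equation $q(z_i,z_{i+1})=\alpha$ reads
\[
x_{i+1}-x_i=y_i\sqrt{\alpha\lambda_i-(1-\lambda_i)^2}.
\]
It can be solved exactly when $\lambda_i\in[\lambda_*,1]$, where $\lambda_*\in(0,1)$ is a root of the radicand. If all the $\lambda_i$ equal $\lambda<1$, the points lie on a Euclidean ray and
\begin{equation}\label{cone}
q(z_i,z_{i+n})=\alpha\left(\frac{\lambda^{-n/2}-\lambda^{n/2}}{\lambda^{-1/2}-\lambda^{1/2}}\right)^2\ge\alpha n^2 .
\end{equation}
If all the $\lambda_i$ equal $1$, then $q(z_i,z_{i+n})=\alpha n^2$. We call this last chain a {\bf cylinder}. It is admissible. It is invariant under rotation by $2\pi/5$ about its axis, under reflection in the plane of any ring, and under the point reflection about the center of any block.

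\begin{lemma}[Junctions]\label{junction}
There are unit vectors $u_1,u_2,u_3$ with $u_i\cdot u_j=-1/\sqrt5$ for $i\neq j$, and an admissible tree of blocks consisting of a central block and three infinite chains, such that the $k$-th chain is eventually a cylinder about the ray $\R_+u_k$. The three chains are congruent by isometries fixing $0$. The tree remains admissible if one chain is deleted and its port is kept as a bead.
\end{lemma}

\begin{proof}
Take the original icosahedral block as the center. Let the $u_k$ point to three pairwise non-adjacent vertices. Fix one of them, $u$, with ball $B_u$, and use $\R u$ as the axis. The two rings of the central block have positions $z_{-1},z_0$ on the geodesic of the half-plane determined by $\Sigma$, and $z_0$ is the ring around $B_u$.

Continue along this geodesic to $z_1,\dots,z_m$. As $m\to\infty$, the points $z_m$ converge to the point where $\Sigma$ meets $\R_+u$, and the ratios $\lambda_m$ converge to $\lambda_*$. After $z_m$, raise the ratios to $1$ in increments of at most $\delta$, and then keep them equal to $1$. We claim that $q(z_i,z_j)>\beta$ for $j-i=n\ge2$, provided that $\delta$ is small and $m$ is large.

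If $j\le m$, the points lie on a geodesic and $q\ge4\alpha$. Since both coordinates are monotone, we have in general, for $i\geq 0$,
\[
|z_i-z_j|\ge\frac1{\sqrt2}\sum_{l=i}^{j-1}|z_l-z_{l+1}|
\ge\sqrt{\frac\alpha2}\,\Big(\sqrt{\lambda_*}\,y_i+(n-1)y_j\Big).
\]
So $q(z_i,z_j)\ge2\alpha\sqrt{\lambda_*}\,(n-1)$. This exceeds $\beta$ once $n$ exceeds an absolute constant $n_0$. For $n\le n_0$ and $j>m$, the ratios between $i$ and $j$ are nearly constant. The claim then follows from \eqref{cone} by continuity and compactness. This proves the claim.

The ball $B_u$ projects to the hyperbolic half-plane bounded by the geodesic through $z_0$ perpendicular to our geodesic. The distance from $z_0$ to $z_1$ exceeds the radius of the discs, since $4\alpha>\beta$. So the rings at $z_1,\dots,z_m$ lie in $B_u$. If $m$ is large, all later rings lie in an arbitrarily thin neighborhood of the ray $R_u$ that starts on $\Sigma$ and runs outward in direction $u$.

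A ball $B_v$ of the central block, distinct from and not adjacent to $B_u$, has $u\cdot v<0$ and does not contain $0$. It therefore misses $R_u$ as well as $B_u$. The three rays $R_{u_k}$ are at positive distance from each other. So the new beads of one chain miss the new beads of the other chains, and they miss all balls of the central block other than the port and its ring. The ring itself is handled by the claim.
\end{proof}

We rescale so that the cylinders at the ends of a junction consist of unit balls. A junction with one chain deleted is an {\bf elbow}.

\subsection{A Flexible Cable}
Let $e$ be a vertical unit vector. Fix a cylinder with axis $\R e$ and a ring $R_0$ of it centered at $0$.

\begin{lemma}[Cables]\label{cable}
There is an admissible bi-infinite chain of blocks, invariant under a translation $\tau(x)=x+Le$, which agrees with this cylinder on a long stretch around $R_0$ and has the following property. For $g$ in a neighborhood $\UU$ of $\tau$ in $\Isom^+(\Hyp^4)$, there is a finite chain $\CC(g)$ from $R_0$ to $gR_0$. It depends continuously on $g$, and $\CC(\tau)$ is one period of the bi-infinite chain.
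\end{lemma}

\begin{proof}
Place an elbow so that one travels in along a vertical line in direction $e$, and out in a direction $v$ with $v\cdot e=1/\sqrt5$. Cut its outgoing cylinder at a distant block. Continue with the image of the elbow under the point reflection about the center of that block. The result is a {\it jog}: it enters along one vertical line and leaves along another, in the same direction $e$.

Join three jogs in succession along long vertical cylinders. Each can be rotated by a multiple of $2\pi/5$ about its incoming axis. We may therefore assume that consecutive jogs have non-parallel horizontal displacements. Follow this piece by its mirror image in the plane of a distant ring. The union leaves along the line on which it entered, and its last ring is a translate $\tau R_0$ of its first. Repeat it periodically.

The axis of the resulting chain is a polygonal line on which the height increases at a definite rate. All beads lie within a bounded distance of this axis. If the straight parts are long, any two beads that meet belong to a common elbow or cylinder. So the chain is admissible.

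Now choose rings along one period, in order, and let $X_1,\dots,X_m$ be the infinitesimal hinge rotations at these rings. Given $\mathbf t\in\R^m$, move the blocks between the $j$-th chosen ring and the next by $\exp(t_1X_1)\cdots\exp(t_jX_j)$. A hinge rotation preserves each ball of its ring, so we again have a chain of blocks. It runs from $R_0$ to $\Phi(\mathbf t)R_0$, where
\[
\Phi(\mathbf t)=\exp(t_1X_1)\cdots\exp(t_mX_m)\,\tau .
\]
It suffices to choose the rings so that the $X_j$ span $\mathfrak{so}(4,1)$. For then $\Phi$ is a submersion at $0$, and a local section defines $\CC(g)$.

Choose three rings on each straight part. Their positions lie on a horocycle, and hence not on a geodesic. So their hinge rotations span the copy of $\mathfrak{sl}_2(\R)$ associated with the axis $b+\R v$ of that part. This copy is spanned by the vector fields
\[
v,\qquad x-b,\qquad K_{b,v}(x)=2\big((x-b)\cdot v\big)(x-b)-|x-b|^2v .
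\]
The directions of the axes span $\R^3$. So the span of the $X_j$ contains all translations and the dilation field $x$. Modulo these fields,
\[
K_{b,v}(x)\equiv K_{0,v}(x)+2\big((x\cdot b)v-(x\cdot v)b\big).
\]
The quotient of $\mathfrak{so}(4,1)$ by the span of these fields is thus identified with $\R^3\oplus\bigwedge^2\R^3$, and $K_{b,v}$ becomes the Pl\"ucker vector $(v,b\wedge v)$ of the axis.

Let $b_0,b_1,b_2,b_3$ be the horizontal positions of the vertical axes of the three jogs. No three consecutive ones are collinear. Hence the vertical axes through $b_0,b_1,b_2$ span the subspace $\R e\oplus(e^\perp\wedge e)$. Modulo this subspace, a slanted axis becomes the Pl\"ucker vector of its horizontal projection. The three projections are the lines $b_0b_1$, $b_1b_2$ and $b_2b_3$. The first two meet only at $b_1$, which is not on the third. So their Pl\"ucker vectors are independent. This accounts for all six dimensions.
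\end{proof}

\subsection{Following an Invariant Tree}

\begin{prop}\label{necklace}
Let $H$ and $\Omega_*$ be as in Theorem \ref{embed}. There is an $H$-invariant admissible tree of blocks with the following properties. The group $H$ acts freely on the underlying tree, with finite quotient. The beads lie in $\Omega_*$, each is disjoint from its non-trivial $H$-translates, and their union is not dense in $S^3$.
\end{prop}

\begin{proof}
{\bf Step 1: Local models.} Take a junction, and on each of its three cylinders choose the ring at a large distance $l$ from $0$. Choose orientation-preserving isometries $p_k$ and $p_k'$ taking $R_0$ to the $k$-th of these rings, whose linear parts send $e$ to $u_k$ and to $-u_k$ respectively. They exist because a ring has mirror symmetries.

Beyond the $k$-th ring, replace the cylinder either by the image under $p_k$ of the forward half of the periodic cable, or by the image under $p'_k$ of its backward half. Each half begins with a long cylinder and stays within a bounded distance of its axis. So for large $l$, all the resulting trees of blocks are admissible. We call these trees, and the periodic cable itself, the {\it models}.

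\smallskip
\noindent{\bf Step 2: The graph.} Choose coordinates with $\infty\notin\Omega_*$. The group $H$ acts freely and properly on $\Omega_*$, and $\pi_1(\Omega_*/H)$ surjects onto $H$. By general position, the 3-manifold $\Omega_*/H$ contains an embedded finite trivalent graph, with smooth edges, whose fundamental group maps isomorphically to $H$. Its preimage $\Theta\subset\Omega_*$ is a tree.

Choose a lift $x_a$ of each vertex. Arrange that the three edges at $x_a$ leave in the directions $u_1,u_2,u_3$. Orient the edges of the quotient graph, and choose for each a lift $c:[0,1]\to\Theta$ from some $x_a$ to some $hx_b$, with $h\in H$. We may parametrize it regularly, with
\[
c'(0)=Lu_k,\qquad c'(1)=-L\,dh_{x_b}(u_{k'})
\]
for the appropriate $k$ and $k'$.

Choose a smooth path $A(t)\in SO(3)$ with $A(t)e=c'(t)/|c'(t)|$, subject to two end conditions. The rotation $A(0)$ is the linear part of $p_k$. The rotation $A(1)$ is the linear part of $p'_{k'}$ followed by the rotational part of $dh_{x_b}$. These conditions can be met by interpolating a rotation about $e$.

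\smallskip
\noindent{\bf Step 3: Placing the blocks.} Let $\epsilon>0$ be small and such that $n=1/\epsilon-2l/L$ is an integer. At $x_a$ place the junction, cut off at the three chosen rings, by the similarity $J_a(x)=x_a+\epsilon x$. Along an edge $c$, put $t_j=\epsilon(j+l/L)$ for $0\le j\le n$, and define the similarities
\[
\tilde g_j(x)=c(t_j)+\epsilon\,\frac{|c'(t_j)|}{L}\,A(t_j)\,x .
\]
Note that $t_n=1-\epsilon l/L$. By first order Taylor expansion, as $\epsilon\to0$,
\[
\tilde g_j^{-1}\tilde g_{j+1}\to\tau\ \text{ uniformly in } j,\qquad
J_a^{-1}\tilde g_0\to p_k,\qquad (hJ_b)^{-1}\tilde g_n\to p'_{k'} .
\]
Set $g_0=J_ap_k$, $g_n=hJ_bp'_{k'}$, and $g_j=\tilde g_j$ for $0<j<n$. Then $g_j^{-1}g_{j+1}$ also tends to $\tau$ uniformly, and lies in $\UU$ for small $\epsilon$. The chains
\[
g_j\,\CC(g_j^{-1}g_{j+1}),\qquad 0\le j<n,
\]
fit together exactly. They join the $k$-th ring of the junction at $x_a$ to the $k'$-th ring of the $h$-translate of the junction at $x_b$. The $H$-translates of all these pieces form a tree of blocks, on which $H$ acts freely with finite quotient.

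\smallskip
\noindent{\bf Step 4: Admissibility.} On a fixed compact part of $\Omega_*$, each bead has diameter $O(\epsilon)$ and lies within $O(\epsilon)$ of the corresponding point of $\Theta$. So for small $\epsilon$ the beads lie in $\Omega_*$, are disjoint from their own non-trivial translates, and miss some open set.

Suppose that, for a sequence $\epsilon\to0$, two distinct non-adjacent beads meet. Since $H$ acts properly, after translating and passing to a subsequence both beads lie in a fixed compact part of $\Omega_*$. The corresponding points of $\Theta$ are then $O(\epsilon)$ apart in $\R^3$. The tree $\Theta$ is embedded, its edges are regular, and the tangent directions at each vertex are distinct. So these points are also $O(\epsilon)$ apart along $\Theta$.

Thus the two beads belong to a connected piece with a bounded number of blocks. Rescale by $1/\epsilon$ and pass to a further subsequence. By Step 3 and the continuity of $\CC$, this piece converges to a similar copy of a piece of one of the models. In the model, the two closed balls are disjoint. This is a contradiction.
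\end{proof}

\subsection{The Embedding Theorem}

\begin{theorem}\label{embed}
Let $H<\Isom^+(\Hyp^4)$ be a discrete free group of finite rank at least two. Let $\Omega_*\subset\Omega(H)$ be a non-empty, connected, $H$-invariant open set. Then there exist a closed hyperbolic 3-manifold $N$, an embedding of $H$ in $\pi_1(N)$ as a retract, and a discrete faithful representation $\rho:\pi_1(N)\to\Isom^+(\Hyp^4)$ extending the inclusion of $H$, with the following properties.
\begin{enumerate}
\item There is a compact set $Q\subset\Omega_*$ such that the limit set of $\rho$ lies in $\Lambda(H)\cup H\cdot Q$.
\item Every parabolic element of $\rho(\pi_1(N))$ is conjugate in $\Isom(\Hyp^4)$ to an element of $H$.
\end{enumerate}
\end{theorem}

\begin{proof}
Take the tree of blocks from Proposition \ref{necklace}, and let $Q$ be the union of one bead from each $H$-orbit. Let $W$ be the right-angled Coxeter group with one generator for each bead, in which generators commute when the beads are adjacent. The group $H$ permutes the beads, so we can form $\Gamma=W\rtimes H$.

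\smallskip
\noindent{\bf The action on $\Hyp^3$.} The group $W$ is the reflection group of the polyhedron $P\subset\Hyp^3$ glued from dodecahedra. The group $H$ acts on $P$ by isometries, freely and cocompactly. Hence $\Gamma$ acts on $\Hyp^3$ as a cocompact lattice.

Let $\Gamma_0$ be the kernel of the homomorphism from $\Gamma$ to a finite product of copies of $\Z/2$, one for each orbit of beads, that kills $H$ and sends each generator of $W$ to the generator for its orbit. Adjacent beads lie in different orbits. So $\Gamma_0$ meets trivially every subgroup $W_\sigma$ generated by a set $\sigma$ of pairwise adjacent beads.

The stabilizer in $\Gamma$ of a point of $P$ is such a subgroup, and $\Gamma_0$ is normal. Hence $\Gamma_0$ acts freely, and $N=\Hyp^3/\Gamma_0$ is a closed hyperbolic 3-manifold. The group $\Gamma_0$ contains $H$ and retracts onto it.

\smallskip
\noindent{\bf The action on $\Hyp^4$.} The beads are the $H$-translates of finitely many balls in $\Omega(H)$. Their diameters therefore tend to zero, and they accumulate only on $\Lambda(H)$. By admissibility, Theorem \ref{poincare} applies. It shows that $W$ acts faithfully on $\Hyp^4$, with a fundamental polyhedron $\PP$ that is $H$-invariant. This gives an action of $\Gamma$.

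Let $o$ be an interior point of $\PP$. If $wh$ moves $o$ to a point of the interior of $\PP$, then $w=1$. Since $H$ is discrete, the action of $\Gamma$ is discrete and faithful. Elements of $\Gamma_0$ involve an even number of reflections, so they preserve orientation. Let $\rho$ be the restriction of the action to $\Gamma_0$.

By Theorem \ref{poincare}(3), every point of $\Gamma o\setminus Ho$ lies in the half-space spanned by a bead. So $\Gamma o$ accumulates only on $\Lambda(H)$ and on the beads. This proves (1).

\smallskip
\noindent{\bf Parabolics.} A compact neighborhood of a bead in $\Omega(H)$ meets only finitely many beads, and there are finitely many orbits of beads. So there is $\delta>0$ such that the hyperplanes spanned by distinct non-adjacent beads are more than $2\delta$ apart.

Let $\gamma\in\Gamma_0$ be parabolic. It moves some point $x$ by less than $\delta$. After conjugating by an element of $W$, we may assume that $x\in\PP$. Let $\sigma$ be the set of beads whose hyperplanes meet the $\delta$-ball about $x$. These beads are pairwise adjacent, and the ball is contained in $W_\sigma\PP$.

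Write $\gamma=wh$. Since $hx\in\PP$ and $whx\in W_\sigma\PP$, Theorem \ref{poincare}(2) gives $w\in W_\sigma$. But $w=\gamma h^{-1}\in\Gamma_0$, so $w=1$. This proves (2).
\end{proof}

\section{Failure of Local Connectivity}\label{failure}

\begin{theorem}\label{main}
There exist a closed hyperbolic 3-manifold $N$ and a discrete faithful representation $\rho:\pi_1(N)\to\Isom^+(\Hyp^4)$ whose limit set is connected but not locally connected. In particular, there is no continuous $\rho$-equivariant map $S^2\to S^3$.
\end{theorem}

\begin{proof}
Apply Theorem \ref{embed} to the group $H$ and the set $\Omega_*$ of Proposition \ref{H}. Let $\Lambda$ be the limit set of $\rho$. It is connected by Lemma \ref{basic}, and
\[
\Lambda(H)\subset\Lambda\subset\Lambda(H)\cup H\cdot Q .
\]
By parts (1) and (3) of Proposition \ref{H}, the point $p\in\Lambda$ has a neighborhood $V\subset\R^3$ in which $\Lambda$ misses $Y$. Therefore the projection $\R\times\C\to\C$ maps $\Lambda\cap V$ into
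\[
\{0\}\cup\bigcup_{n\in\Z}3^n\Delta .
\]
The point $0$ is a connected component of this set. So every connected subset of $\Lambda\cap V$ that contains $p$ lies in the line $\R\times\{0\}$.

By Proposition \ref{H}(2), every neighborhood of $p$ contains points of $\Lambda$ off this line. Hence $\Lambda$ is not locally connected at $p$. The last assertion follows from Lemma \ref{basic}.
\end{proof}

\section{Applications}\label{applications}

\subsection{Geometrically Infinite Actions without Parabolics}
A free Kleinian group in $S^2$ acts on $S^3$, preserving both balls bounded by $S^2$. So Theorem \ref{embed} applies to the degenerate handlebody groups of \cite{Mj17}.

\begin{cor}\label{degenerate}
Let $H<\Isom^+(\Hyp^3)$ be a finitely generated free Kleinian group without parabolics whose limit set is $S^2$. Then there are a closed hyperbolic 3-manifold $N$ and a discrete faithful representation $\rho:\pi_1(N)\to\Isom^+(\Hyp^4)$ that has no parabolics and is geometrically infinite. The quotient of its domain of discontinuity has a non-compact component, M\"obius equivalent to $\Hyp^3/H$.
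\end{cor}

\begin{proof}
Let $\Omega_*$ be one of the two open balls bounded by $S^2$, and let $\Omega'$ be the other. Theorem \ref{embed} gives $\rho$, and it has no parabolics. The beads lie in $\Omega_*$, so $\Omega'$ is a component of the domain of discontinuity. Every element of $\Gamma\setminus H$ maps $\Omega'$ into a bead. So the stabilizer of $\Omega'$ is $H$, and $\Omega'/H$ is a component of the quotient.

This component is not compact, because $H$ is free. A geometrically finite group without parabolics acts cocompactly on its domain of discontinuity. Hence $\rho$ is geometrically infinite.
\end{proof}

\subsection{Representations without Parabolics}
Theorem \ref{embed} also reduces the search mentioned in Remark \ref{limits} to a problem about free groups.

\begin{cor}\label{reduction}
Suppose that a finitely generated free discrete group $H<\Isom^+(\Hyp^4)$ has no parabolics, preserves a component of $\Omega(H)$, and admits no continuous equivariant map $\partial H\to S^3$. Then some closed hyperbolic 3-manifold group has a discrete faithful representation into $\Isom^+(\Hyp^4)$ with no parabolics and no Cannon-Thurston map.
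\end{cor}

\begin{proof}
The hypotheses force $H$ to have rank at least two. Take $N$ and $\rho$ from Theorem \ref{embed}. A retract of a hyperbolic group is quasiconvex, so $\partial H$ embeds equivariantly in $\partial\pi_1(N)$. A Cannon-Thurston map for $\rho$ would restrict to a continuous equivariant map on $\partial H$.
\end{proof}

\begin{thebibliography}{GLT}

\bibitem[Ag]{Ag} I. Agol, \emph{Criteria for virtual fibering}, J. Topol. 1 (2008), 269--284.

\bibitem[An1]{An1} E. M. Andreev, \emph{Convex polyhedra of finite volume in Loba\v cevski\u\i\ space}, Mat. Sb. 83 (1970), 256--260.

\bibitem[An2]{An2} E. M. Andreev, \emph{The intersection of the planes of the faces of polyhedra with acute angles}, Mat. Zametki 8 (1970), 521--527.

\bibitem[AT]{AT} B. N. Apanasov and A. V. Tetenov, \emph{Nontrivial cobordisms with geometrically finite hyperbolic structures}, J. Differential Geom. 28 (1988), 407--422.

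\bibitem[BR]{BR} O. Baker and T. Riley, \emph{Cannon-Thurston maps do not always exist}, Forum Math. Sigma 1 (2013), e3.

\bibitem[CT]{CT} J. W. Cannon and W. P. Thurston, \emph{Group invariant Peano curves}, Geom. Topol. 11 (2007), 1315--1355.

\bibitem[Da]{Da} M. W. Davis, \emph{Groups generated by reflections and aspherical manifolds not covered by Euclidean space}, Ann. of Math. 117 (1983), 293--324.

\bibitem[Du]{Du} B. Dular, \emph{A surface-group action on real-hyperbolic space with no Cannon--Thurston map}, preprint, arXiv:2611.03855.

\bibitem[Fr]{Free} \emph{A real hyperbolic convex cocompact group with a free subgroup without Cannon-Thurston map and another free subgroup with proper conjugation}, preprint, arXiv:2612.12693.

\bibitem[GLT]{GLT} M. Gromov, H. B. Lawson and W. Thurston, \emph{Hyperbolic 4-manifolds and conformally flat 3-manifolds}, Publ. Math. IH\'ES 68 (1988), 27--45.

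\bibitem[JM]{JM} D. Johnson and J. J. Millson, \emph{Deformation spaces associated to compact hyperbolic manifolds}, in Discrete Groups in Geometry and Analysis, Progr. Math. 67, Birkh\"auser, 1987, 48--106.

\bibitem[Ka]{Ka} M. Kapovich, \emph{On the absence of Sullivan's cusp finiteness theorem in higher dimensions}, Amer. Math. Soc. Transl. Ser. 2, 163 (1995), 77--89.

\bibitem[KP]{KP} M. Kapovich and L. Potyagailo, \emph{On the absence of Ahlfors' finiteness theorem for Kleinian groups in dimension three}, Topology Appl. 40 (1991), 83--91.

\bibitem[MO]{MO} Y. Matsuda and S. Oguni, \emph{On Cannon-Thurston maps for relatively hyperbolic groups}, J. Group Theory 17 (2014), 41--47.

\bibitem[Mj14]{Mj14} M. Mj, \emph{Cannon-Thurston maps for surface groups}, Ann. of Math. 179 (2014), 1--80.

\bibitem[Mj17]{Mj17} M. Mj, \emph{Cannon-Thurston maps for Kleinian groups}, Forum Math. Pi 5 (2017), e1.

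\bibitem[Th]{Th} W. P. Thurston, \emph{Three dimensional manifolds, Kleinian groups and hyperbolic geometry}, Bull. Amer. Math. Soc. 6 (1982), 357--381.

\bibitem[Vi]{Vi} E. B. Vinberg, \emph{Hyperbolic reflection groups}, Russian Math. Surveys 40 (1985), 31--75.

\end{thebibliography}

\end{document}
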